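# Facets and Stiffness of Random Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study integer-valued random surfaces on $\mathbb Z^2$ with convex, periodic, nearest-neighbor gradient potentials. Examples include the solid-on-solid and discrete Gaussian models at every temperature.

We prove that the surface tension $\sigma$ is continuously differentiable away from the dual of the period lattice. Every point of non-differentiability is a smooth phase and gives a strictly convex crystal facet. Elsewhere the stiffness $\det D^2\sigma$ is bounded by an absolute constant.

For Lipschitz potentials we also bound the stiffness from below. We deduce that $\sigma$ is locally $C^{1,\alpha}$ away from the facet slopes, and that the height variance grows at least logarithmically at all but finitely many slopes.

The main tool is an inequality between the partition functions of a torus and its double covers. It is proved by a geometric operation called *flooding*.

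## 1 Introduction

An equilibrium crystal consists of flat facets joined by rounded regions. Which facets can occur, and how rounded is the rest?

In a random surface model, the crystal is the graph of the Legendre transform $\sigma^*$ of the surface tension $\sigma$. A facet is a cusp of $\sigma$, and the curvature of the rounded part is governed by $1/\det D^2\sigma$. For dimer models the exact solution answers both questions [3, 12]: cusps lie in the dual of the period lattice, and elsewhere $\det D^2\sigma=\pi^2$.

For general convex potentials, Sheffield [22] proved that $\sigma$ is strictly convex, so the crystal has no sharp edges. He conjectured [22, §10.1.1] that $\sigma$ is infinitely differentiable off the dual lattice and that its cusps are exactly the smooth phases. We prove the first conjecture to first order and one implication of the second. We also obtain inequalities that take the place of the dimer equation.

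### 1.1 Potentials and surface tension

Fix a full-rank lattice $\mathcal L\subset\mathbb Z^2$. Each edge $e=(x,x+e_i)$ carries a convex function $V_e:\mathbb Z\to[0,\infty]$ tending to $\infty$ at $\pm\infty$, and the family $(V_e)$ is $\mathcal L$-periodic. The energy of $\phi:\mathbb Z^2\to\mathbb Z$ is $\sum_eV_e(\nabla_e\phi)$. These are the *simply attractive potentials* of [22]. The potential is *$A$-Lipschitz*, for an integer $A\ge1$, if every $V_e$ is infinite outside $[-A,A]$.

The *surface tension* $\sigma(u)$ is the infimum of the specific free energy $SFE(\mu)$ over $\mathcal L$-invariant gradient measures of slope $u$. Let $U$ be the interior of $\{\sigma<\infty\}$, assumed non-empty. Write $\partial\sigma$ for the subdifferential and $\mathcal L^*$ for the dual lattice. A gradient Gibbs measure is *smooth* if it is the gradient of a Gibbs measure on heights, and *rough* otherwise.

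We use the following results [22, Theorems 8.6.2 and 9.1.1, Corollary 9.1.2].

- The function $\sigma$ is convex, and it is strictly convex on $U$.
- For each $u\in U$, exactly one invariant measure $\mu_u$ of slope $u$ has $SFE(\mu_u)=\sigma(u)$. It is an extremal gradient Gibbs measure, and it is rough unless $u\in\mathcal L^*$.

### 1.2 Overview of results

Let $\mathcal C$ be the set of points of $U$ at which $\sigma$ is not differentiable.

**Theorem 1.1.** *The following hold for every simply attractive potential.*

1. *If $u\in\mathcal C$, then $\mu_u$ is smooth, $u\in\mathcal L^*$, and $\partial\sigma(u)$ is a strictly convex set with non-empty interior. In particular, $\sigma$ is $C^1$ on $U\setminus\mathcal L^*$.*
2. *Every Borel set $B\subset U\setminus\mathcal C$ satisfies $|\partial\sigma(B)|\le10^4|B|$, where $|\cdot|$ is area. That is, $\det D^2\sigma\le10^4$ on $U\setminus\mathcal C$ in the sense of Aleksandrov.*

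**Theorem 1.2.** *For an $A$-Lipschitz potential, $\det D^2\sigma\ge(\log2)^2(7A)^{-4}$ on $U$ in the same sense. Consequently $\sigma$ is in $C^{1,\alpha}_{\rm loc}\cap W^{2,1}_{\rm loc}$ on $U\setminus\mathcal C$, for some $\alpha=\alpha(A)>0$.*

**Theorem 1.3.** *For every Lipschitz potential there is a $c>0$ such that, for all but finitely many $u\in U$,*
$$\liminf_{n\to\infty}\ \frac1{n^2\log n}\sum_{x\in[-n,n]^2}\operatorname{Var}_{\mu_u}\big(\phi(x)-\phi(0)\big)\ge c .$$
*The possible exceptions are rational slopes with bounded denominators.*

To state the main tool, let $\Lambda\subset\mathcal L$ be a full-rank lattice, with index $|\Lambda|$ in $\mathbb Z^2$. A function has *slope $u$* on $\Lambda$ if $\phi(x+w)=\phi(x)+u\cdot w$ for all $x$ and all $w\in\Lambda$. Let $\Omega(\Lambda,u)$ be the set of integer-valued functions of slope $u$, and let $H_\Lambda$ be the energy of one period. Put
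$$Z(\Lambda,u)=\sum_{\phi\in\Omega(\Lambda,u)/\mathbb Z}e^{-H_\Lambda(\phi)} .$$
This vanishes unless $u\in\Lambda^*$.

**Theorem 1.4 (doubling inequality).** *If $\Lambda'\subset\Lambda$ has index two and $u\in(\Lambda')^*$, then*
$$\big|Z(\Lambda',u)-Z(\Lambda,u)^2\big|\le\sum_{v\ne0}Z(\Lambda,u+v)\,Z(\Lambda,u-v).$$

Chapter 2 collects facts about tori, and Chapter 3 proves Theorem 1.4. Chapter 4 uses it to show that if one slope dominates on a single torus, then $\sigma$ has a cusp there. Excessive stiffness forces such domination, which gives Theorem 1.1. Chapters 5 and 6 treat Lipschitz potentials.

### 1.3 Differences from previous work

For real-valued surfaces with uniformly convex potentials, Armstrong and Wu [2] proved that $\sigma$ is $C^2$. For integer heights, Lammers and Tassy [15] extended strict convexity to more general interactions. At zero slope, Lammers [14] proved a dichotomy between localization and logarithmic roughness for a class of even potentials. Durand and Lammers [8] related differentiability of the surface tension to the BKT transition of the XY model.

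Logarithmic roughness of tilted surfaces is known in perturbative regimes. These include high temperature (Ott and Schweiger [17], building on [10]) and models close to dimers (Giuliani, Mastropietro and Toninelli [11]; Laslier and Lubetzky [16]). The latter works obtain Gaussian scaling limits, which we do not. Our theorems require no small parameter, symmetry or solvability.

Several ideas come from elsewhere.

- Cluster swapping is from [22].
- Inequalities for graph covers were proved by Ruozzi [21] for log-supermodular models, and by Csikvári and Imolay [5] for Eulerian orientations.
- For dimers, passing to a double cover replaces the characteristic polynomial $P(z,w)$ by $P(z,w)P(-z,w)$ [12]. Our cusp criterion is modeled on Purbhoo's lopsidedness criterion for amoebas [20], and Theorem 1.1(2) on the area bound of Passare and Rullgård [18].
- Flooding resembles Pitman's transform of a random walk [19].
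- Roughness was deduced from a bound on the curvature of the free energy in [7], where the bound comes from the Bethe ansatz.

## 2 Tori and cluster swaps

This chapter rewrites cluster swapping in a form suited to double covers and derives crude finite-size bounds.

We write $f_\Lambda(u)=-|\Lambda|^{-1}\log Z(\Lambda,u)$, and $P_{\Lambda,u}$ for the Gibbs measure on $\Omega(\Lambda,u)/\mathbb Z$. This measure is $\mathcal L$-invariant. Entropy and relative entropy are denoted $\operatorname{Ent}$ and $\mathcal H$. Constants $c,C$ may depend on the potential. Note that $V_e(\eta)\ge c|\eta|-C$.

### 2.1 Pairs of surfaces

Fix $\Lambda$ and $u$ with $2u\in\Lambda^*$. Given $\phi_1,\phi_2$ whose slopes sum to $2u$, put $s=\nabla(\phi_1+\phi_2)$ and $\psi=\phi_1-\phi_2$. The edge $e$ has weight $q_e(\nabla_e\psi)$, where
$$q_e(j)=\exp\Big(-V_e\big(\tfrac{s_e+j}2\big)-V_e\big(\tfrac{s_e-j}2\big)\Big),\qquad j\equiv s_e \pmod 2 .$$
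This function is even and, by convexity, decreases to zero in $|j|$. Hence $q_e(j)$ is the sum of the non-negative numbers $q_e(\ell)-q_e(\ell+2)$ over $\ell=|j|,|j|+2,\dots$.

An *environment* $\omega=(s,\ell)$ consists of such an $s$ and of $\Lambda$-periodic integers $\ell_e\ge0$ with $\ell_e\equiv s_e\pmod 2$. Its weight $\pi(\omega)$ is the product of $q_e(\ell_e)-q_e(\ell_e+2)$ over one period. A function $\psi:\mathbb Z^2\to\mathbb Z$ is *admissible* if
$$|\nabla_e\psi|\le\ell_e\quad\text{and}\quad\nabla_e\psi\equiv\ell_e\pmod2\qquad\text{for all }e.$$
Let $\mathsf S_\omega(m)$ count the admissible functions of slope $m$, modulo constants. Then
$$Z(\Lambda,u+\tfrac m2)\,Z(\Lambda,u-\tfrac m2)=\sum_\omega\pi(\omega)\,\mathsf S_\omega(m).\tag{2.1}$$

For an admissible $\psi$ and an edge $e=(x,y)$, let $I_e$ be the interval of length $\ell_e$ centered at $(\psi(x)+\psi(y))/2$. Its endpoints are integers, and it contains $\psi(x)$ and $\psi(y)$. Moreover,
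$$c\in I_e\iff|\psi(x)-c|+|\psi(y)-c|\le\ell_e .$$
The *clusters at level $c\in\mathbb Z$* are the components of the graph on $\mathbb Z^2$ with edge set $\{e:c\notin I_e\}$. The sign of $\psi-c$ is constant on each cluster. Replacing $\psi$ by $2c-\psi$ on any union of clusters preserves both admissibility and the clusters at level $c$. This is the cluster swap of [22, §8.1].

### 2.2 Double covers

Let $\Lambda'\subset\Lambda$ have index two, let $u\in(\Lambda')^*$, and fix $w\in\Lambda\setminus\Lambda'$. A function $\phi\in\Omega(\Lambda',u)$ defines the pair $\phi_1=\phi$, $\phi_2=\phi(\cdot+w)-u\cdot w$.

For this pair, $s$ is $\Lambda$-periodic. The function $\psi$ is *twisted*: its gradient is invariant under $\Lambda'$ and changes sign under translation by $w$. If $\mathsf T_\omega$ counts twisted admissible functions modulo constants, then
$$Z(\Lambda',u)=\sum_\omega\pi(\omega)\,\mathsf T_\omega .\tag{2.2}$$
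For twisted $\psi$, the sum $\psi(x)+\psi(x+w)$ is a constant with the parity of $2u\cdot w$. We normalize it to be $0$ if $u\in\Lambda^*$, and $1$ otherwise.

For a periodic admissible $\psi$, call a level *good* if none of its clusters contains two sites that differ by an element of $\Lambda\setminus\Lambda'$. Let $N(\psi)$ be the number of good levels.

**Lemma 2.1.** *If $u\in\Lambda^*$, then $\mathsf T_\omega=\sum_\psi N(\psi)$, summed over periodic admissible $\psi$ modulo constants.*

**Proof.** The right side counts the periodic $\psi$ for which level $0$ is good. For a normalized twisted $\psi$, the clusters at level $0$ form a periodic partition. This partition has the same separation property, since $\psi$ has constant sign on each cluster.

For every such partition, fix a function $\varepsilon:\mathbb Z^2\to\{\pm1\}$ that is constant on the parts, is $\Lambda'$-periodic, and changes sign under $w$. Multiplication by $\varepsilon$ is a bijection between the two families. ∎

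Write $h(y)=\phi(y)-u\cdot y$. The bijection *cuts* a surface on $\Lambda'$ into two surfaces on $\Lambda$, defined up to a common constant, with
$$\{h_1(y),h_2(y)\}=\{h(y),h(y+w)\}\quad\text{for every }y.\tag{2.3}$$
So far we have not used planarity. We may add further periodic edges with convex potentials.

### 2.3 Finite-size bounds

We use the following consequence of [22, Theorems 6.2.1 and 6.2.2], obtained by tiling a torus with boxes as in [22, Corollary 6.1.5]. If $\mu$ is an invariant measure of slope $u\in U\cap\Lambda^*$, then
$$\limsup_{k\to\infty}f_{2^k\Lambda}(u)\le SFE(\mu).\tag{2.4}$$
This remains true after adding a bounded, periodic, finite-range gradient potential.

**Lemma 2.2.** *Let $\Lambda$ have a basis of total length $p$. Whenever $Z(\Lambda,u)>0$,*
$$f_\Lambda(u)\ge\sigma(u)-Cp|\Lambda|^{-1}\log(C+\sigma(u)).$$
*Uniformly over $u\in\Lambda^*$ in a compact subset of $U$,*
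$$f_\Lambda(u)\le\sigma(u)+C|\Lambda|^{-1}\log(2|\Lambda|).$$

**Proof.** Write $f=f_\Lambda(u)$. Linear growth of $V_e$ gives $\operatorname{Ent}(P_{\Lambda,u})\le\frac12\mathbb EH_\Lambda+C|\Lambda|$. By $\mathcal L$-invariance, every edge therefore satisfies
$$\mathbb EV_e(\nabla_e\phi)\le C(C+f),\qquad\operatorname{Ent}(\nabla_e\phi)\le C\log(C+f).\tag{2.5}$$

Choose a connected periodic grid with at most $Cp$ edges per period whose complement has finite components. Let $Y(b)$ be the total weight of the surfaces equal to $b$ on the grid. Filling all the components in the plane independently gives a $\Lambda$-invariant measure of slope $u$ and specific free energy $-|\Lambda|^{-1}\log Y(b)$. Hence $\log Y(b)\le-|\Lambda|\sigma(u)$. Since $\log Z=\mathbb E\log Y(b)+\operatorname{Ent}(b)$, the first bound follows from (2.5).

For the second bound, rounding the mean height function of $\mu_u$ shows that $f\le C$. A good level belongs to some $I_e$, so $N\le\sum_e(\ell_e+1)$, summed over one period. Given the pair, the mean of $\ell_e$ is at most $C(1+V_e(\nabla_e\phi_1)+V_e(\nabla_e\phi_2))$. Lemma 2.1 and (2.5) now give
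$$Z(\Lambda',u)\le C|\Lambda|\,Z(\Lambda,u)^2 .$$
Iterate through the lattices $2^k\Lambda$ and apply (2.4). ∎

**Lemma 2.3.** *For $u,v\in\Lambda^*$, we have $Z(\Lambda,u+v)Z(\Lambda,u-v)\le Z(\Lambda,u)^2$.*

**Proof.** Klartag and Lehec [13] proved the following. If non-negative functions on $\mathbb Z^n$ satisfy
$$F_1(a)F_2(b)\le F_3\big(\lfloor\tfrac{a+b}2\rfloor\big)\,F_4\big(\lceil\tfrac{a+b}2\rceil\big)\quad\text{for all }a,b,$$
then $\sum F_1\sum F_2\le\sum F_3\sum F_4$.

Apply this to the weights of surfaces vanishing at the origin. The two roundings of $(\phi_1+\phi_2)/2$ have slope $u$. On each edge, their gradients have the same sum as those of $\phi_1,\phi_2$ and differ by at most one. So their total energy is no larger. ∎

**Lemma 2.4.** *Fix a rational $u\in U$. Let $L\to\infty$ with $\Lambda=L\mathbb Z^2\subset\mathcal L$ and $u\in\Lambda^*$. If $\mathcal H(\nu_L|P_{\Lambda,u})=o(L^2)$, then the average of the $\mathcal L$-translates of $\nu_L$ converges locally to $\mu_u$.*

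**Proof.** The free energy per site tends to $\sigma(u)$, and the mean energies are bounded. Take a subsequential limit $\mu$ of the averages, along which the mean gradients also converge. Let $u'$ be the slope of $\mu$. If the $V_e$ grow only linearly, we must exclude $u'\ne u$.

The limiting mean gradient minus the mean gradient of $\mu$ equals $\nabla\xi$, for a real function $\xi$ of slope $u-u'$. Let $\theta$ be the energy per site of $\xi$ for the recession functions of the $V_e$. Lower semicontinuity gives $\sigma(u)\ge SFE(\mu)+\theta$.

On the other hand, add $\lfloor t\xi+\zeta\rfloor$, with $\zeta$ uniform in $[0,1)$, to a sample of $\mu$. This gives
$$\sigma(u'+t(u-u'))\le SFE(\mu)+t\theta\qquad(t\ge0).$$
The left side is convex in $t$ and meets this affine upper bound at $t=1$. It is therefore affine, and strict convexity gives $u'=u$. Thus $\mu$ is a minimizer of slope $u$. ∎

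## 3 Flooding

In this chapter we prove Theorem 1.4. By (2.1) and (2.2), it suffices to fix $\omega$ and show that
$$|\mathsf T_\omega-\mathsf S_\omega(0)|\le\sum_{m\ne0}\mathsf S_\omega(m).\tag{3.1}$$
Informally, we view a surface of non-zero slope as a hillside on which rain has fallen. Water collects in the hollows, and its depth is a periodic function. We compare both sides of (3.1) with the number of possible depth functions.

### 3.1 Depths and water levels

A cycle $\gamma$ of the torus $\mathbb Z^2/\Lambda$ has a displacement $[\gamma]\in\Lambda$. The *rank* of a periodic edge set is the rank of the group generated by the displacements of its cycles.

By planarity, two cycles with independent displacements share a vertex. So an edge set of rank two has a $\Lambda$-invariant component in the plane, and any periodic edge set vertex-disjoint from it has rank zero.

For a periodic integer function $r\ge0$ and an edge $e=(x,y)$, put
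$$d_e=\max\{\ell_e-r(x)-r(y),0\}.$$
A *water level* for $r$ is an integer function $n$ such that $n-r$ is admissible and
$$|\nabla_en|\le d_e,\qquad\nabla_en\equiv d_e\pmod2\qquad\text{for all }e.\tag{3.2}$$

If $r$ has one water level, then every $n$ satisfying (3.2) is one. Indeed, when $d_e>0$, admissibility on $e$ follows from (3.2). When $d_e=0$, the gradient of $n-r$ on $e$ does not depend on $n$.

Let $\mathcal R$ be the set of $r$ that have a water level and for which $\{e:d_e=0\}$ has rank less than two.

**Lemma 3.1.** *For admissible $\psi$, put $r_\psi=\max\{\psi-1,-\psi\}$. If $r_\psi$ is periodic, it has a water level, and*
$$\{e:d_e=0\}=\{e:I_e\ge1\}\cup\{e:I_e\le0\}.$$
*Each function $r$ equals $r_\psi$ for at most two admissible $\psi$.*

**Proof.** We check that $n=1_{\{\psi\ge1\}}$ is a water level. If $n(x)\ne n(y)$, then $|\nabla_e\psi|=r_\psi(x)+r_\psi(y)+1$, so $d_e$ is positive and odd. Otherwise $\nabla_e\psi=\pm\nabla_er_\psi$, and $d_e$ is even. In that case $d_e=0$ exactly when $I_e\ge1$ or $I_e\le0$.

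Finally, $\psi(x)$ is either $r(x)+1$ or $-r(x)$, and these have opposite parities. Admissibility determines $\psi$ modulo two up to a constant. ∎

**Lemma 3.2.** $2|\mathcal R|\le\sum_{m\ne0}\mathsf S_\omega(m)$.

**Proof.** Call a water level $n$ *drained* if every site starts an infinite path along which $n$ drops by exactly $d_e$ across each edge $e$ and tends to $-\infty$.

*A drained water level can be recovered from $\psi=n-r$.* We have
$$\max I_e=\tfrac12\big(n(x)+n(y)+\ell_e-r(x)-r(y)\big).$$
By (3.2), this is at least $\max\{n(x),n(y)\}$ when $n(x)\neq n(y)$. It is at most that maximum when $|\nabla_en|=d_e$. It follows that
$$n(x)=\min_\gamma\ \max_{e\in\gamma}\ \max I_e ,$$
where $\gamma$ ranges over the paths from $x$ on which $\psi\to-\infty$. Indeed, every such path has a first edge on which $n$ falls below $n(x)$, and a draining path attains the bound. Hence $\psi$ modulo constants determines $r$.

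It remains to find, for each $r\in\mathcal R$, two drained water levels with distinct non-zero slopes.

*A steepest water level.* Consider the polytope of real periodic edge functions $j$ that satisfy $|j_e|\le d_e$ and have zero circulation around every face. Such a $j$ of slope $m$ exists exactly when
$$m\cdot[\gamma]\le d(\gamma):=\sum_{e\in\gamma}d_e\quad\text{for every simple directed cycle }\gamma\text{ of the torus}.\tag{3.3}$$
Since $\{d_e=0\}$ has rank less than two, some non-zero $m$ is orthogonal to all cycles with $d(\gamma)=0$. A small multiple of it satisfies (3.3). So for some $w\in\Lambda$, the maximum of $m\cdot w$ over the polytope is positive.

Since $r$ has a water level, $d$ has an even sum around each face. Thus $(j+d)/2$ ranges over the flows on the dual graph of the torus with given integer capacities and integer sources. By the integrality theorem for flows, the maximum is attained at a $j$ with $j\equiv d\pmod2$. This $j$ is the gradient of a water level $n_0$, of some slope $m\ne0$.

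No larger multiple of $m$ satisfies (3.3). Therefore some cycle $\gamma$ has $m\cdot[\gamma]=d(\gamma)>0$. Along $\gamma$, the function $n_0$ rises by exactly $d_e$ across each edge.

*Draining it.* Let $\tilde\gamma$ be the full preimage of $\gamma$ in the plane, and let $\operatorname{dist}_d$ be the path distance with edge lengths $d_e$. Put
$$n(x)=\min_{y\in\tilde\gamma}\big(n_0(y)+\operatorname{dist}_d(x,y)\big).$$
Then $n-n_0$ is non-negative and even, and it vanishes on $\tilde\gamma$. The function $n$ satisfies (3.2) and has slope $m$. It is drained: follow a minimizing path to $\tilde\gamma$, then follow $\tilde\gamma$ backwards.

The same construction applied to $-n_0$ gives a drained water level of slope $-m$. ∎

### 3.2 Proof of the doubling inequality

Suppose first that $u\notin\Lambda^*$, so that $\mathsf S_\omega(0)=0$. A normalized twisted function satisfies $\psi(x+w)=1-\psi(x)$, so $r_\psi$ is periodic. The indicator $1_{\{\psi\ge1\}}$ is constant on the components of $\{d_e=0\}$, so none of them is $\Lambda$-invariant. Hence $r_\psi\in\mathcal R$. Lemma 3.1 gives $\mathsf T_\omega\le2|\mathcal R|$, and Lemma 3.2 gives (3.1).

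Now suppose that $u\in\Lambda^*$. For a periodic admissible $\psi$, define
$$c^+=\max\{c:\{I_e\ge c\}\text{ has rank two}\},\qquad c^-=\min\{c:\{I_e\le c\}\text{ has rank two}\}.$$
Planarity gives $c^+\le c^-$, and every good level lies in $[c^+,c^-]$. If $c^+=c^-=c$, then $\{I_e>c\}$ and $\{I_e<c\}$ both have rank zero, so $c$ is good. In all cases,
$$|N(\psi)-1|\le c^--c^+ .$$

For each integer $c$ with $c^+\le c<c^-$, the sets $\{I_e\ge c+1\}$ and $\{I_e\le c\}$ are vertex-disjoint and have rank less than two. Their union therefore also has rank less than two, so $r_{\psi-c}\in\mathcal R$. By Lemmas 2.1 and 3.1,
$$|\mathsf T_\omega-\mathsf S_\omega(0)|\le\sum_\psi(c^--c^+)\le2|\mathcal R|.$$
Lemma 3.2 again gives (3.1). ∎

## 4 Cusps and the upper bound on stiffness

We first show that a rational cusp is a smooth phase. We then give a criterion for a cusp that involves a single torus. Together these imply Theorem 1.1.

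### 4.1 Rough phases have no cusps

**Proposition 4.1.** *If $u\in U$ is rational and $\mu_u$ is rough, then $\sigma$ is differentiable at $u$.*

**Proof.** Choose $q$ with $q\mathbb Z^2\subset\mathcal L$ and $qu\in\mathbb Z^2$. Let $\Lambda=L\mathbb Z^2$, with $L$ a large multiple of $q$. Fix an integer $k\ge1$. No constant $C$ below depends on $k$.

*A periodic boundary condition.* Let $Y(b)$ be the total weight of the surfaces in $\Omega(\Lambda,u)$ that equal $b$ on the column $x_1=0$. By (2.5), $\max_b Y(b)\ge e^{-CL}Z(\Lambda,u)$.

The four functions theorem [1] gives $Y(b)Y(b')\le Y(b\vee b')Y(b\wedge b')$, so the maximum of two maximizers is a maximizer. Also, $Y$ is invariant under $b\mapsto b(\cdot+qe_2)-qu_2$. Taking the maximum over an orbit gives a maximizer $b^*$ fixed by this map.

Let $\nu$ be the Gibbs measure with boundary values $b^*$. Its gradient law has relative entropy at most $CL$, so Lemma 2.4 applies to it.

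*Most heights are spread out.* Let $\psi$ be the difference of two independent samples of $\nu$. Call $x$ *pinned* if $\mathbb P(|\psi(x)|<k)\ge\frac12$. We claim that the fraction of pinned sites tends to zero as $L\to\infty$.

Suppose instead that a positive fraction of some coset $x_0+\mathcal L$ is pinned. For each such $x$, choose an integer $a_x$ with $\nu(|\phi(x)-a_x|<k)\ge\frac12$. Average the laws of $\phi(\cdot+x-x_0)-a_x$ over these $x$. Pass to a subsequence along which the probability of every finite height pattern converges.

The gradients are tight, so the limit is a non-zero finite Gibbs measure on heights. By Lemma 2.4, its gradient marginal is bounded by a multiple of $\mu_u$. Since $\mu_u$ is extremal, that marginal is a multiple of $\mu_u$. This contradicts roughness.

*Inserting steps.* By the claim and vertical periodicity, for large $L$ some column has no pinned site. At each of its sites, symmetry gives $\mathbb P(\psi\ge k)\ge\frac14$. By the FKG inequality, $\psi\ge k$ on the whole column with probability at least $4^{-L}$.

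Cut the torus open along $x_1=0$, and introduce the variables $\ell_e$ on all edges except those within the two boundary columns. On the event above, reflect all clusters at level $k$ that meet the column $x_1=L$. These clusters have $\psi<k$, so they cannot reach $x_1=0$.

This map is injective and preserves weight. On $x_1=L$ it raises $\phi_1$ by $k$ and lowers $\phi_2$ by $k$. With $v=ke_1/L$, we obtain
$$Z(\Lambda,u+v)Z(\Lambda,u-v)\ge4^{-L}Y(b^*)^2\ge e^{-CL}Z(\Lambda,u)^2.$$
Lemma 2.2 gives $\sigma(u+v)+\sigma(u-v)-2\sigma(u)\le C/L$. So the width of $\partial\sigma(u)$ in direction $e_1$ is at most $C/k$. Since $k$ is arbitrary, this width is zero. The same argument applies to $e_2$. ∎

### 4.2 A finite criterion for a cusp

Given a basis $w_1,w_2$ of $\Lambda$, write $\|m\|=|m\cdot w_1|+|m\cdot w_2|$.

**Lemma 4.2.** *Let $u\in U\cap\Lambda^*$. Suppose that for some $\lambda\in\mathbb R^2$ and $\eta\le e^{-12}$,*
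$$Z(\Lambda,u+m)\,e^{|\Lambda|\lambda\cdot m}\le\eta^{\|m\|}Z(\Lambda,u)\qquad\text{for all }m\in\Lambda^*.\tag{4.1}$$
*Then $\lambda$ is an interior point of $\partial\sigma(u)$.*

**Proof.** The doubling inequality is unchanged if the factors $e^{|\Lambda|\lambda\cdot m}$ are absorbed into $Z$, so we absorb them.

Let $\epsilon=\sum_{m\ne0}Z(\Lambda,u+m)/Z(\Lambda,u)\le5\eta$. For a double cover, Theorem 1.4 gives
$$Z(\Lambda',u)\ge(1-\epsilon^2)Z(\Lambda,u)^2,\qquad\sum_{v}Z(\Lambda',v)\le(1+\epsilon)^2Z(\Lambda,u)^2.$$
So the analog of $\epsilon$ for $\Lambda'$ is at most $2\epsilon/(1-\epsilon)$. A second doubling gives $Z(2\Lambda,u)\ge\frac12Z(\Lambda,u)^4$.

Applying the upper bound in Theorem 1.4 twice gives, for $m\in\Lambda^*$,
$$\frac{Z(2\Lambda,u+m/2)}{Z(\Lambda,u)^4}\le\sum_{m_1+\dots+m_4=2m}\eta^{\sum\|m_i\|}\le(2\eta)^{2\|m\|}\Big(\sum_{m'\in\Lambda^*}2^{-\|m'\|}\Big)^4=3^8(2\eta)^{2\|m\|}.$$
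Thus (4.1) holds for $2\Lambda$, with basis $2w_1,2w_2$, and with $\eta$ replaced by $8\cdot3^8\eta^2$. Since $8\cdot3^8e^{-12}<\frac12$, it holds for $2^j\Lambda$ with $\eta$ replaced by $2^{-2^j}$.

Take logarithms, divide by $4^j|\Lambda|$, and apply Lemma 2.2. For a dense set of $y$ with $u+y\in U$, we find
$$\sigma(u+y)\ge\sigma(u)+\lambda\cdot y+|\Lambda|^{-1}\|y\|\log2 .\qquad∎$$

### 4.3 Proof of Theorem 1.1

Let $\mathcal C_0$ be the set of rational $u\in U$ for which $\partial\sigma(u)$ has non-empty interior. By Proposition 4.1, these slopes are smooth. Hence $\mathcal C_0\subset\mathcal L^*$, and $\mathcal C_0$ is discrete.

By strict convexity, $\partial\sigma(U)$ is open and $\sigma^*$ is $C^1$ on it. So $\mathcal A=\partial\sigma(U\setminus\mathcal C_0)$ is open. By Aleksandrov's theorem, $\sigma^*$ has a second-order expansion at almost every point of $\mathcal A$. We claim that
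$$\det D^2\sigma^*\ge10^{-4}\quad\text{at every such point}.\tag{4.2}$$

Suppose this fails at $\lambda_0$, and let $u_0=\nabla\sigma^*(\lambda_0)$. Choose a matrix $B>D^2\sigma^*(\lambda_0)$ with $\det B<10^{-4}$. For small $y$,
$$\sigma(u_0+y)\ge\sigma(u_0)+\lambda_0\cdot y+\tfrac12y\cdot B^{-1}y.$$
Put $M=\frac12B^{-1}$, so that $\sqrt{\det M}>50$. Let $\Pi$ be the quadratic polynomial with Hessian $M$, value $\sigma(u_0)$ and gradient $\lambda_0$ at $u_0$. On a small closed disc about $u_0$, the function $\sigma-\Pi$ has its unique minimum at $u_0$.

Choose lattices $\Lambda_k\subset\mathcal L$ with bases $w_i=kM^{1/2}e_i+O(1)$. Uniformly in $m$,
$$|\Lambda_k|\,m\cdot Mm=(1+o(1))\sqrt{\det M}\,\big((m\cdot w_1)^2+(m\cdot w_2)^2\big).\tag{4.3}$$
Let $u_k$ minimize $f_{\Lambda_k}-\Pi$ over the points of $\Lambda_k^*$ in the disc, and put $\lambda_k=\nabla\Pi(u_k)$. By Lemma 2.2, $u_k\to u_0$. For $m\in\Lambda_k^*$, consider
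$$|\Lambda_k|\big(f_{\Lambda_k}(u_k+m)-f_{\Lambda_k}(u_k)-\lambda_k\cdot m\big).$$

- If $u_k+m$ lies in the disc, this is at least $\frac12|\Lambda_k|\,m\cdot Mm$. By (4.3), it is at least $12\|m\|$ for large $k$.
- Outside the disc, $\sigma$ exceeds its supporting plane by at least $c|m|$. The error in Lemma 2.2 is $o(1)$ times this excess. So the quantity is at least $c|\Lambda_k||m|\ge ck\|m\|$.

Thus (4.1) holds for large $k$, and $u_k\in\mathcal C_0$. This is impossible, since $u_k\to u_0\notin\mathcal C_0$. So (4.2) holds.

Integrating (4.2) over $\partial\sigma(B)$ gives $|B|\ge10^{-4}|\partial\sigma(B)|$ for every Borel set $B\subset U\setminus\mathcal C_0$.

It remains to show that, for $u\in U$, the boundary of $\partial\sigma(u)$ contains no segment. We use a classical argument going back to Aleksandrov.

Suppose there is such a segment. Subtract from $\sigma^*$ its supporting plane along the segment, and choose affine coordinates $(s,t)$. We obtain a convex Lipschitz function $g\ge0$ on $[-1,1]\times[0,1]$ with $g(s,0)=0$, where the points with $t>0$ lie in $\mathcal A$. By (4.2), $g_{ss}g_{tt}\ge c$ almost everywhere.

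Since $0\le g\le Ct$, convexity gives $\int_{-1/2}^{1/2}g_{ss}\,ds\le Ct$. By Cauchy–Schwarz, $\int_{-1/2}^{1/2}g_{tt}\,ds\ge c/t$ for almost every $t$. This is not integrable in $t$, which contradicts the Lipschitz property.

Hence each $\partial\sigma(u)$ is a point or a strictly convex set with non-empty interior. The area bound excludes the second case when $u\notin\mathcal C_0$. So $\mathcal C=\mathcal C_0$. ∎

## 5 The lower bound on stiffness

From now on the potential is $A$-Lipschitz, and $K=7A$. We show that swaps at all levels in $K\mathbb Z$ can be performed simultaneously, and deduce Theorem 1.2.

### 5.1 Swapping at many levels

**Proposition 5.1.** *Let $u\in\Lambda^*$. Then*
$$\sum_{v\text{ primitive in }\Lambda^*}Z(\Lambda,u+Kv)\,Z(\Lambda,u-Kv)\le2Z(\Lambda,u)^2.\tag{5.1}$$
*Moreover, let $\Lambda=\langle w_1,w_2\rangle$ and $\Lambda'=\langle w_1,2w_2\rangle$, and let $v\in\Lambda^*$ be primitive with $v\cdot w_1=0$. Then*
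$$Z(\Lambda,u+Kv)\,Z(\Lambda,u-Kv)\le Z(\Lambda',u).\tag{5.2}$$

**Proof.** Fix $\omega$ with positive weight, and an admissible $\psi$ with $\psi(0)=0$. Call an edge *closed* if $I_e$ contains a multiple of $K$, and call that multiple its *level*. Since $\ell_e\le2A$, the intervals around a face together have diameter at most $6A<K$. So all closed edges of a face have the same level.

The components of the remaining edges, including isolated sites, will be called *blocks*. On each block, $\psi$ stays between two consecutive multiples of $K$.

Let $\varepsilon$ be a function that is constant on blocks. To an edge $(x,y)$ assign the value
$$\begin{cases}\varepsilon(y)(\psi(y)-c)-\varepsilon(x)(\psi(x)-c)&\text{if it is closed with level }c,\\ \varepsilon(x)(\psi(y)-\psi(x))&\text{otherwise.}\end{cases}$$
Around each face, this is the gradient of $\varepsilon\cdot(\psi-c)$ for a single $c$. So it is the gradient of a function $\psi^\varepsilon$ with $\psi^\varepsilon(0)=0$, which is linear in $\varepsilon$.

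If $\varepsilon$ takes values $\pm1$, then $\psi^\varepsilon$ is admissible and $\psi^\varepsilon\equiv\varepsilon\psi\pmod{2K}$. It has the same closed edges as $\psi$, and $(\psi^\varepsilon)^{\varepsilon'}=\psi^{\varepsilon\varepsilon'}$.

Now suppose that $\psi$ has slope $2Kv$, with $v$ primitive. The partition into blocks is then periodic. Since $\psi$ is bounded on each block, a block can be invariant only under translations orthogonal to $v$.

*Proof of (5.2).* These translations lie in $\Lambda'$. We can therefore choose a sign function $\varepsilon$, depending only on the partition, that is $\Lambda'$-periodic and changes sign under $w_2$. The map $\psi\mapsto\psi^\varepsilon$ is injective and produces a twisted function. Hence $\mathsf S_\omega(2Kv)\le\mathsf T_\omega$.

*Proof of (5.1).* Let $\varepsilon$ be the indicator of one block in the plane. Up to a constant, $\psi^\varepsilon$ equals $\psi$ on that block. On each component of the complement it is constant, equal to one of the two adjacent multiples of $K$.

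Summing over translates, we see that each block of the torus contributes $0$ or $\pm Kv$ to the slope. Only blocks that wind around the torus can contribute, so the partition determines $v$ up to sign.

Choose periodic signs $\varepsilon$ uniformly at random. Then $\psi^\varepsilon$ is uniform on the orbit of $\psi$. Its slope is $Kv$ times a sum of an even number of independent signs. This sum equals $2$, or $-2$, no more often than it equals $0$. Summing over orbits gives
$$\sum_{v\text{ primitive}}\mathsf S_\omega(2Kv)\le2\,\mathsf S_\omega(0).\qquad∎$$

### 5.2 Proof of Theorem 1.2

Let $\sigma$ have a second-order expansion at $u_0\in U$, and take $M>D^2\sigma(u_0)$. Define $\Pi$ and $\Lambda_k$ from $M$ as in Section 4.3. Now $\sigma-\Pi$ has a strict local maximum at $u_0$. Let $u_k$ maximize $f_{\Lambda_k}-\Pi$ on a small disc, so that $u_k\to u_0$.

Let $v$ be any of the four vectors of $\Lambda_k^*$ with $\|v\|=1$. By (4.3),
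$$Z(\Lambda_k,u_k+Kv)Z(\Lambda_k,u_k-Kv)\ge e^{-K^2\sqrt{\det M}-o(1)}Z(\Lambda_k,u_k)^2.$$
So (5.1) gives $K^2\sqrt{\det M}\ge\log2$. Letting $M$ decrease to $D^2\sigma(u_0)$ proves the bound almost everywhere, and hence in the sense of Aleksandrov.

A strictly convex function whose Monge–Ampère measure has density between two positive constants is locally $C^{1,\alpha}$ by Caffarelli [4], and locally $W^{2,1}$ by De Philippis and Figalli [6]. ∎

## 6 Logarithmic roughness

The two bounds on stiffness determine partition functions on well-shaped tori up to a constant factor. We then cut such a torus in half repeatedly and show that a positive fraction of the cuts each contribute to the variance.

Fix $u\in U\setminus\mathcal L^*$. In this chapter, constants depend only on the potential and on the parameter $\epsilon$ below. The meaning of "large" may also depend on $u$.

### 6.1 Adapted tori

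Put $D(y)=\sigma(u+y)-\sigma(u)-\nabla\sigma(u)\cdot y$ and $S_t=\{D\le t\}$. Theorems 1.1 and 1.2 allow us to use the standard theory of such sections [9, Chapter 4]. It provides $\alpha\in(0,\frac12]$ depending only on $A$, a number $t_0=t_0(u)>0$ with $u+S_{t_0}\subset U$, and centered ellipses $E_t$ of area $t$, such that
$$c\,b^{\alpha}E_t\subset S_{bt}\subset C\,b^{1-\alpha}E_t\qquad(b\ge1,\ bt\le t_0).\tag{6.1}$$

Write $|y|_t$ for the norm with unit ball $E_t$. Call $\Lambda$ *$\epsilon$-adapted* if every non-zero $m\in\Lambda^*$ has $|m|_{1/|\Lambda|}\ge\epsilon$. By Minkowski's theorem, $\Lambda^*$ then has a basis whose vectors have norms comparable to one.

**Proposition 6.1.** *Let $\Lambda$ be $\epsilon$-adapted with $|\Lambda|$ large. If $u'\in\Lambda^*$ and $|u'-u|_{1/|\Lambda|}\le1$, then*
$$\big|\log Z(\Lambda,u')+|\Lambda|\sigma(u')\big|\le C.$$

**Proof.** Put $t=1/|\Lambda|$ and $G=D/t$. Take the basis of $\Lambda$ dual to the one above. By (6.1), its total length $p$ is $o(|\Lambda|)$.

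Double the two basis vectors alternately, obtaining lattices $\Lambda^{(j)}$ of index $2^j$ in $\Lambda$. Their duals have mesh comparable to $2^{-j/2}$ in the norm $|\cdot|_t$. For $u+y$ in the $j$th dual lattice, put
$$g_j(y)=|\Lambda|\big(f_{\Lambda^{(j)}}(u+y)-\sigma(u)-\nabla\sigma(u)\cdot y\big).$$
Fix a large constant $a_0$. Let $a\ge a_0$ be the least number such that, for all $j$,
$$g_j\ge\tfrac34G-a\ \text{ everywhere},\qquad g_j\le\tfrac54G+a\ \text{ on }S_{t_0}.\tag{6.2}$$
By Lemma 2.2, $a=o(|\Lambda|)$. The same lemma shows that (6.2) holds without the term $a$ wherever $G\ge\delta|\Lambda|$, for any fixed $\delta>0$ and large $|\Lambda|$.

Take $\delta$ small, fix $y$ with $G(y)<\delta|\Lambda|$, and put $b=a+G(y)$. We claim that
$$|g_{j+1}(y)-g_j(y)|\le Cb^{1-\alpha}2^{-j/2}.\tag{6.3}$$

*Upper bound.* By (6.1) and (6.2), $|g_j|\le Cb$ on $y+b^\alpha E_t$. By Lemma 2.3, $g_j$ is convex along lattice lines. So it changes by at most $Cb^{1-\alpha}2^{-j/2}$ over $K$ mesh steps from $y$. Now apply (5.2).

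*Lower bound.* By Theorem 1.4,
$$e^{-2^{j+1}(g_{j+1}(y)-g_j(y))}\le\sum_z e^{-2^j(g_j(y+z)+g_j(y-z)-2g_j(y))}.$$
Each term is at most one, by Lemma 2.3. Put $b'=\max\{G(y+z),G(y-z)\}$, and let $C_1$ be a large constant. At most $C2^jb^2$ terms have $b'\le C_1b$.

For the other terms, (6.2) bounds the second difference below by $b'/2$. Also $b'/2\ge1+|z|_t$. This follows from (6.1) when $b't\le t_0$, and otherwise from $p=o(|\Lambda|)$ and the linear growth of $D$. So these terms have a bounded sum, and (6.3) follows.

Since $g_j(y)\to G(y)$, summing (6.3) gives
$$|g_j(y)-G(y)|\le Cb^{1-\alpha}\le\tfrac14(a+G(y))+C.$$
By minimality, $a\le\max\{a_0,a/4+C\}$. So $a$ is bounded. Take $j=0$ and $y=u'-u$. ∎

**Lemma 6.2.** *Let $\Lambda_0$ be $\epsilon$-adapted with $|\Lambda_0|$ large. There is a chain $\Lambda_0\supset\Lambda_1\supset\cdots$, each of index two in the last, in which every lattice is $c$-adapted.*

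**Proof.** We may assume that $\epsilon$ is small. It suffices to find, for a fixed large $k$, an $\epsilon$-adapted sublattice of index $2^k$, and to repeat. Put $\Gamma=\Lambda_0^*$ and $t=2^{-k}/|\Lambda_0|$. By (6.1), for large $k$ every non-zero $v\in\Gamma$ has $|v|_t\ge1$.

Choose $\Gamma'\supset\Gamma$ uniformly among the lattices with $\Gamma'/\Gamma$ cyclic of order $2^k$. It has a non-zero vector of norm less than $\epsilon$ only if it contains $2^{-i}v$, for some primitive $v\in\Gamma$ with $|v|_t/\epsilon\le2^i\le2^k$. For a given $v$, this has probability at most $\epsilon/|v|_t$.

At most $2+Cs^22^{-k}$ primitive vectors have norm at most $s$. Summing over $1\le|v|_t\le\epsilon2^k$ bounds the probability of failure by $C\epsilon$, with an absolute constant $C$. ∎

### 6.2 Repeated cutting

For $\phi\in\Omega(\Lambda,u')$, let $\bar h$ and $Q(\phi)$ be the mean and variance of $h(y)=\phi(y)-u'\cdot y$ over one period.

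**Lemma 6.3.** *For every $C_1$ there are $q_0$ and $c>0$ with the following property. Let $\Lambda_0\supset\dots\supset\Lambda_J$ be a chain with indices two, and let $u'\in U\cap\Lambda_0^*$ have order at least $q_0$ modulo $\mathcal L^*$. Suppose that*
$$\zeta_j:=\log Z(\Lambda_j,u')+|\Lambda_j|\sigma(u')\in[-C_1,C_1]\quad\text{for all }j.$$
*If $J$ is large and $\mathcal H(\nu|P_{\Lambda_J,u'})\le J^2$, then $\nu(Q)\ge cJ$.*

**Proof.** Write $P_j=P_{\Lambda_j,u'}$ and $\nu_J=\nu$. Given $\nu_{j+1}$, sample $\phi$ from it, sample the $\ell_e$ from their conditional law, and cut $\phi$ as in (2.3). Let $\nu_j$ be the average of the gradient laws of the two pieces.

Put $\Delta=\bar h_1-\bar h_2$ and $\delta_j=\mathbb E\Delta^2$. Cutting preserves the multiset of heights, so
$$\nu_{j+1}(Q)=\nu_j(Q)+\delta_j/4.$$
We may therefore assume that $\sum_j\delta_j\le J$.

Let $H_j=\mathcal H(\nu_j|P_j)$. Let $G_j$ be the relative entropy of the two gradients with respect to $P_j\otimes P_j$. Cutting is injective and preserves weight. Passing to gradients forgets only the relative additive constant, which can be recovered from $\lfloor\Delta\rfloor$. Hence
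$$2H_j\le G_j\le H_{j+1}+2\zeta_j-\zeta_{j+1}+\operatorname{Ent}(\lfloor\Delta\rfloor)\le H_{j+1}+C+\delta_j .$$
So the initial entropy is halved at every cut, and $\sum_{j\le J/2}G_j\le C_2J$, with $C_2$ depending only on $C_1$. At least $J/4$ indices have $G_j\le4C_2$.

Translating one surface by $z\in\mathcal L$ preserves $P_j\otimes P_j$ and shifts $\Delta$ modulo one by $u'\cdot z$. Under this measure, the event $\operatorname{dist}(\Delta,\mathbb Z)\le1/q_0$ therefore has probability at most $3/q_0$.

When $G_j\le4C_2$, the entropy inequality bounds the actual probability of this event by $(4C_2+\log2)/\log(q_0/3)$. For large $q_0$ this is at most $\frac12$. Thus $\delta_j\ge1/(2q_0^2)$ for at least $J/4$ indices. ∎

### 6.3 Rational approximation

**Lemma 6.4.** *Fix $a\ge1$. For every large $R$ there is a $\rho$ with $cR^{1/(2a+4)}\le\rho\le R$ and the following property. Every disc of radius $C\rho$ centered within distance $\rho^a$ of the origin contains a $z\in\mathcal L$ with $\operatorname{dist}(u\cdot z,\mathbb Z)\le C/\rho$.*

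**Proof.** Let $q\ge1$ be least such that $|qu-p|\le1/R$ for some $p\in\mathcal L^*$. If $q\le R^{1/(a+2)}$, take $\rho=R^{1/(a+2)}$ and $z\in q\mathcal L$.

Otherwise, put $1/\rho=\min_{0<j<q}\operatorname{dist}(ju,\mathcal L^*)>1/R$. The pigeonhole principle gives $q\le C\rho^2$. If the minimum equals $|ju-p'|$, then $qp'-jp$ is a non-zero vector of $\mathcal L^*$ of length at most $2q/\rho$. So $\rho\le Cq$.

The point $p/q$ has order $q$ modulo $\mathcal L^*$. Considering its multiples $jp/q$ with $|j|\le q/2$, we see that the lattice $\mathcal L^*+\mathbb Zp/q$ has no non-zero vector shorter than $1/(2\rho)$. Its dual therefore has covering radius at most $C\rho$.

It follows that, in any disc of radius $C\rho$, the numbers $(p/q)\cdot z$ with $z\in\mathcal L$ take every value in $q^{-1}\mathbb Z/\mathbb Z$. Meanwhile $(u-p/q)\cdot z$ varies by at most $C/q$ over the disc. ∎

### 6.4 Proof of Theorem 1.3

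We exclude the slopes whose order modulo $\mathcal L^*$ is less than the $q_0$ of Lemma 6.3. Since $U$ is bounded, there are finitely many.

*Choosing the tori.* Given a large $R$, apply Lemma 6.4 with $a=1+1/\alpha$. Choose $t$ so that the long semi-axis of $E_t$ is comparable to $1/\rho$. By (6.1), $1/t\le\rho^a$.

Pick $z_1,z_2\in\mathcal L$ with $\operatorname{dist}(u\cdot z_i,\mathbb Z)\le C/\rho$, each within $C\rho$ of a large fixed multiple of one of the two semi-axes of the polar ellipse of $E_t$. Label them so that $|z_1|\le C\rho$. The lattice $\Lambda_0=\langle z_1,z_2\rangle$ has index comparable to $1/t$ and is $c$-adapted.

Define $u'\in\Lambda_0^*$ by rounding each $u\cdot z_i$ to the nearest integer. Then $|u'-u|_t\le C/\rho$. For large $R$, the slope $u'$ is close to $u$, so it has order at least $q_0$.

Take the chain of Lemma 6.2, and choose $J$ with $2^J$ comparable to $\rho^{1/4}$. Let $x$ be the primitive vector of $\Lambda_J$ in the direction of $z_1$. Let $\Lambda\subset\Lambda_J$ be a sublattice of index two that does not contain $x$. Since $2^Jz_1\in\Lambda_J$,
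$$|x|\le C\rho^{5/4},\qquad|(u'-u)\cdot x|\le C\rho^{-3/4},\qquad|u'-u|_{1/|\Lambda|}\le C\rho^{-3/4}.$$
Proposition 6.1 applies to $u'$ on $\Lambda$ and on every $\Lambda_j$ with $j\le J$.

Let $\kappa>0$ be small. We suppose that
$$\operatorname{Var}_{\mu_u}(\phi(x)-\phi(0))\le\kappa^2\log\rho\tag{6.4}$$
and derive a contradiction for large $\rho$. No constant $C$ below depends on $\kappa$.

*From the plane to the torus.* Let $X_i$ be the average of $|h(y+x)-h(y)|^i$ over $y$, for $i=1,2$. Put
$$\theta=\rho^{-3/4},\qquad u''=u+(u'-u)/\theta,\qquad\mu=(1-\theta)\mu_u+\theta\mu_{u''}.$$
Then $\mu$ has slope $u'$, and $SFE(\mu)\le\sigma(u')+C/|\Lambda|$. The variance of $\phi(x)-\phi(0)$ under $\mu_{u''}$ is at most $C|x|$ [22, proof of Lemma 8.2.7]. Since $\theta\sqrt{|x|}\le C$, we get
$$\mu(X_1)\le\kappa\sqrt{\log\rho}+C.$$

Put $\beta=\kappa^{-1}\sqrt{\log\rho}$, and add edges $(y,y+x)$ with the convex potential $\beta|\Lambda|^{-1}|h(y+x)-h(y)|$. Lemma 2.1 holds for the enlarged graph. On any cover, the number of good levels is at most $C$ times its number of sites. Iterating as in Lemma 2.2, and using (2.4) and Proposition 6.1, gives
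$$P_{\Lambda,u'}\big(e^{-\beta X_1}\big)\ge\exp\big(-\beta\mu(X_1)-C\log|\Lambda|\big)\ge\rho^{-C}.$$

So the measure proportional to $e^{-\beta X_1}P_{\Lambda,u'}$ has relative entropy at most $C\log\rho$, and under it $X_1$ has mean at most $C\kappa\sqrt{\log\rho}$. This measure is $\mathcal L$-invariant, and each height difference is log-concave under it [22, Lemma 8.2.4]. Hence $X_2$ has mean at most $C\kappa^2\log\rho$. Jensen's inequality gives
$$P_{\Lambda,u'}\big(e^{-X_2/\kappa^2}\big)\ge\rho^{-C}.\tag{6.5}$$

*From one increment to a flat surface.* For a finite-energy $g\in\Omega(\Lambda_J,u')$, put
$$\Psi(g)=\sum_{\phi\in\Omega(\Lambda_J,u')}\exp\Big(-H_{\Lambda_J}(\phi)-\kappa^{-2}\operatorname*{avg}_y\,(\phi(y)-g(y))^2\Big).$$
Cutting $\Lambda$ down to $\Lambda_J$ turns $X_2$ into the average of $(\phi_1-\phi_2)^2$, by (2.3). So (6.5) and Proposition 6.1 give
$$\max_g\Psi(g)\ge\rho^{-C}Z(\Lambda_J,u').$$

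As in Section 4.1, the maximizers of $\Psi$ are closed under maxima, under $\mathcal L$-translations and under adding integers. Take the translates of one maximizer, shift each by an integer so that $\sup_y(g(y)-u'\cdot y)\in(0,1]$, and form their maximum.

The result is a maximizer with $g(y)-u'\cdot y\in(0,1]$ on a whole coset of $\mathcal L$. By the Lipschitz property, it stays within $C$ of the plane everywhere. Summing over the additive constant of $\phi$, we get
$$P_{\Lambda_J,u'}\big(e^{-Q/(2\kappa^2)}\big)\ge\rho^{-C}$$
for large $\rho$.

The corresponding tilted measure $\nu$ has relative entropy at most $C\log\rho$, and $\nu(Q)\le C\kappa^2\log\rho$. For small $\kappa$, this contradicts Lemma 6.3.

*Conclusion.* Thus (6.4) fails. For every large $R$, there is an $x\in\mathcal L$ with $|x|\le CR^{5/4}$ and $\operatorname{Var}(\phi(x)-\phi(0))\ge c\log R$. Take $R=\sqrt n$. By $\mathcal L$-invariance,
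$$\operatorname{Var}(\phi(x)-\phi(0))\le2\operatorname{Var}(\phi(y)-\phi(0))+2\operatorname{Var}(\phi(y-x)-\phi(0)).$$
Averaging over $y\in[-n/2,n/2]^2$ proves the theorem. ∎

## 7 Open problems

### 7.1 The remainder of Sheffield's conjectures

We have not proved higher differentiability of $\sigma$, nor that every smooth phase is a cusp. By Lemma 4.2, the latter would follow from verifying (4.1) on one torus.

### 7.2 Optimal bounds on stiffness

We made no attempt to optimize the constant $10^4$. Can it be replaced by the dimer value $\pi^2$? Does a positive lower bound hold without the Lipschitz assumption, for instance locally in the slope for the solid-on-solid model?

### 7.3 Fluctuations

Theorem 1.3 leaves out finitely many rational slopes, and it gives no matching upper bound. We expect logarithmic variance at every slope outside $\mathcal C$.
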